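# Homogenization on randomly perforated domains up to the percolation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary stationary ergodic connected open set, we prove that sequences of bounded energy are compact if and only if the homogenized energy is elliptic. This holds for gradients and for elasticity, with no assumption on the boundary. We then verify ellipticity for the complement of a Poisson Boolean model (the Swiss cheese model), in every dimension and at every intensity below its percolation threshold. For this we prove supercritical sharpness of the vacant set. We also prove the quenched invariance principle for reflected Brownian motion on both phases of the Boolean model. Finally, we show that in dimension at least three the Swiss cheese model has no uniform extension operator, even from $H^1$ to $W^{1,1}$.

## 1. Introduction and results

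### Previous work

*Compactness.* Homogenizing a nonlinear problem on a perforated domain requires a substitute for Rellich's theorem. The usual substitute is an extension operator; see [3, Ch. 8] and the recent survey in [4]. Heida [1] constructed extensions $W^{1,p}\to W^{1,r}$ for irregular geometries, including symmetric gradients. For a union of Poisson balls he needs $p>d$ and $pr/(p-r)<2$, which excludes $p=2$. He leaves the complement of the balls open.

Linear scalar problems can be homogenized without extension [5]. For a nonlinear problem outside Poisson balls, Heida, Jahnel and Vu [2] homogenize a regularized geometry, assuming that the balls form finite clusters. They prove that the effective conductivity is positive in the subcritical regime of the balls, and ask whether this positivity alone permits a direct passage to the limit.

*Percolation.* The Grimmett–Marstrand theorem [6] and local uniqueness are known for the union of the balls [7, 8], and supercritical sharpness is known for Voronoi percolation [10] and for transitive graphs [11]. For the vacant set, the planar case follows from duality [12], and the non-percolating phase was treated in [9]. To my knowledge, its percolating phase in $d\ge3$ has remained open; see the overview in [10]. The gap is large. Simulations in $d=3$ put the percolation of the balls at about 29% covered volume, while the vacant set percolates up to about 97%.

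*Diffusion.* Annealed invariance principles in continuum percolation are due to Tanemura [13] and Osada–Saitoh [14]. Takeuchi's quenched theorem [15] requires a uniform small-scale isoperimetric inequality. He verifies it for the Poisson cluster only after enlarging its balls.

### Arbitrary stationary domains

Let $d\ge2$ and $1<p<\infty$. Let $(\tau_x)_{x\in\mathbb R^d}$ be a measurable, measure-preserving, ergodic action on a countably generated probability space $(\Omega,\mathbb P)$. We identify a random variable $g$ with the field $g(\tau_x\omega)$ and write $g_\varepsilon(x)=g(\tau_{x/\varepsilon}\omega)$.

A *stationary domain* is a random set $P$, almost surely nonempty, open and connected, whose indicator $\chi$ is such a field. Put $\theta=\mathbb E\chi>0$.

Let $D$ be either the gradient of scalar functions or the symmetric gradient of vector fields. Its kernel consists of the constants or of the infinitesimal rigid motions. Define $\odot$ by $D(\eta a)=a\odot\nabla\eta$ for scalar $\eta$ and constant $a$. Let $\mathcal S$ be the space of smooth stationary fields that are bounded together with each derivative. The homogenized energy is
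$$W(\xi)=\inf_{\phi\in\mathcal S}\mathbb E\big[\chi\,|\xi+D\phi|^p\big].$$
Call $W$ *elliptic* if $W(a\odot k)>0$ for all $a\ne0$ and $k\neq0$. For gradients this says that the effective conductivity is positive. For elasticity it is the strict Legendre–Hadamard condition.

Fix a bounded Lipschitz domain $Q$. Let $H_\varepsilon$ be the completion of $C_c^\infty(Q)|_{\varepsilon P}$ under
$$\|u\|_\varepsilon=\|u\|_{L^p(\varepsilon P)}+\|Du\|_{L^p(\varepsilon P)}.$$
We write $u_\varepsilon\to u$ if $\|u_\varepsilon-u\|_{L^q(\varepsilon P)}\to0$ for every $1\le q<p$.

**Theorem 1.** For every stationary domain, the following are equivalent.

1. $W$ is elliptic.
2. Almost surely, every sequence $u_\varepsilon\in H_\varepsilon$ with $\varepsilon\to0$ and $\sup\|u_\varepsilon\|_\varepsilon<\infty$ has a subsequence converging to some $u\in W^{1,p}_0(Q)$.
3. Almost surely, there are linear maps $E_\varepsilon:H_\varepsilon\to W^{1,p}(\mathbb R^d)$, uniformly bounded as $\varepsilon\to0$, such that $\|E_\varepsilon u-u\|_{L^q(\varepsilon P)}\le o(1)\|u\|_\varepsilon$ for every $1\le q<p$.

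This gives the direct limit for variational problems of the type that motivates [1]. Call $P$ *locally Lipschitz* if near each boundary point it is the subgraph of a Lipschitz function. No uniformity is required.

**Corollary 2.** Suppose $W$ is elliptic, $P$ is locally Lipschitz, and $\gamma=\mathbb E\,\mathcal H^{d-1}(\partial P\cap[0,1)^d)<\infty$. Let $G$ be continuous for $x\in\overline Q$, with $c|u|^p-C\le G(x,u)\le C(1+|u|^p)$. Let $F$ be bounded and Lipschitz, with $F(0)=0$. Then, almost surely, the infimum over $H_\varepsilon$ of
$$\int_{Q\cap\varepsilon P}\Big(\tfrac1p|Du|^p+G(x,u)\Big)dx+\varepsilon\int_{Q\cap\varepsilon\partial P}F(u)\,d\mathcal H^{d-1}$$
converges to the minimum over $W_0^{1,p}(Q)$ of
$$\int_Q\Big(\tfrac1pW(Du)+\theta G(x,u)+\gamma F(u)\Big)dx.$$
Almost minimizers converge along subsequences to minimizers.

### Boolean models

Take a Poisson process of intensity $\lambda>0$, with i.i.d. radii in $(0,1]$. Let $O$ be the union of the open balls, and let the *vacant set* $V$ be the complement of the union of the closed balls. Let $\lambda_*$ be the supremum of the intensities at which $V$ percolates, and $\lambda_c$ the infimum of those at which $O$ percolates. Unbounded components are almost surely unique [12].

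Write $\Lambda_R=[-R,R]^d$. A point $y$ of an open set $S$ is *$R$-long* if it is joined in $S$ to $y+\partial\Lambda_R$. The *local uniqueness event* $\mathcal U_R(S)$ says that $\Lambda_{R/4}$ contains an $R$-long point, and that any two $R$-long points of $\Lambda_{2R}$ are joined in $S\cap\Lambda_{20R}$.

**Theorem 3 (supercritical sharpness of the vacant set).** For every $d\ge2$ and $\lambda<\lambda_*$ there are $c,C>0$ such that, for all $R\ge1$,
$$\mathbb P\big(\mathcal U_R(V)^c\big)\le Ce^{-cR},\qquad 
\mathbb P\big(0\text{ is $R$-long and its vacant component is bounded}\big)\le Ce^{-cR}.$$
Moreover, $V$ percolates in the slab $\mathbb R^2\times[-C,C]^{d-2}$.

**Theorem 4.** Let $P$ be the unbounded component of $V$ with $\lambda<\lambda_*$, or of $O$ with unit radii and $\lambda>\lambda_c$.

(a) For every $p\in(1,\infty)$ and both choices of $D$, we have $W(\xi)\ge c|\xi|^p$ with $c>0$. Hence all the conclusions of Theorem 1 and Corollary 2 hold.

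(b) Let $\mathbf B$ be normally reflected Brownian motion in $\overline P$. For almost every configuration and every starting point in $P$, the process $(\varepsilon\mathbf B_{t/\varepsilon^2})_{t\ge0}$ converges in law to Brownian motion with covariance $\sigma^2I$. Here $\sigma^2=W(e_1)/\theta>0$, computed with $p=2$ and $D=\nabla$.

Thus the medium conducts and is elastically rigid throughout the supercritical phase. I do not treat the critical intensities or rates of convergence.

The approximate extensions in Theorem 1 cannot be replaced by exact ones.

**Proposition 5.** Let $d\ge3$, $p=2$ and $D=\nabla$. Let $P$ be the unbounded vacant component for unit radii and any $0<\lambda<\lambda_*$. Almost surely, there is no constant $C$ such that, for all small $\varepsilon$, every $u\in H_\varepsilon$ has an extension $U\in W^{1,1}(Q)$ with $\|\nabla U\|_{L^1(Q)}\le C\|u\|_\varepsilon$.

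### Methods

There are two main new arguments. The first (Section 2) obtains compactness from stationary divergence-free fields and a weak-type estimate. The duality between these fields and $W$ is classical [3, 5].

The second (Section 4) proves local uniqueness at the given intensity, without sprinkling. The difficulty is that an explored vacant path may end in a tunnel formed by balls that have already been revealed, so the usual uniform finite-energy argument fails. We instead delete balls along a moving front and prove a differential inequality. Comparing pivotal probabilities by local modification goes back to [16].

Section 3 adapts the exploration of [6], with seeds in an independent layer as in [11]. Erasing whole cells plays the role of the sprinkled finite energy in [10]. Section 6 uses Moser iteration for the corrector as in [17], and a covering argument as in [18].

## 2. Proof of Theorem 1 and Corollary 2

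We use the ergodic theorem in the following form: if $g\in L^s(\Omega)$ and $1\le s<\infty$, then almost surely $g_\varepsilon\rightharpoonup\mathbb Eg$ in $L^s_{\rm loc}$. It is applied to countably many variables, none depending on $(u_\varepsilon)$, so one null set suffices.

Let $\Sigma$ consist of the fields $\sigma\in L^{p'}(\Omega)$, valued in the same space as $\xi$, such that $\sigma=\chi\sigma$ and $\mathbb E[\sigma\cdot D\phi]=0$ for all $\phi\in\mathcal S$. Their realizations are divergence-free on $\mathbb R^d$. Hence, for smooth $u$,
$$\operatorname{div}(\sigma_\varepsilon u)=\sigma_\varepsilon\cdot Du.\tag{2.1}$$
The Hahn–Banach formula for the distance to a subspace gives
$$\tfrac1pW(\xi)=\sup_{\sigma\in\Sigma}\Big(\xi\cdot\mathbb E\sigma-\tfrac1{p'}\mathbb E|\sigma|^{p'}\Big).\tag{2.2}$$
In particular, the null space of the seminorm $W^{1/p}$ is the orthogonal complement of $\{\mathbb E\sigma:\sigma\in\Sigma\}$. Fix a countable dense set $\Sigma_0\subset\Sigma$.

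Let $\|u_\varepsilon\|_\varepsilon\le1$. By density we may assume $u_\varepsilon\in C_c^\infty(Q)$. Fix an open ball $B\supset\overline Q$.

**Step 1: microscopic oscillations vanish.** We claim that, for every $R$,
$$\int_{\mathbb R^d}\int_{B_R}\chi_\varepsilon(x)\chi_\varepsilon(x+\varepsilon y)\,|u_\varepsilon(x+\varepsilon y)-u_\varepsilon(x)|\,dy\,dx\longrightarrow0.\tag{2.3}$$

Put $\operatorname{Osc}(v)=\iint_{(P\cap B_{2R})^2}|v(y)-v(y')|\,dy\,dy'$ and fix $\delta>0$. If $|P\cap B_M|\ge\theta|B_M|/2$, every affine map $\pi$ satisfies
$$|B_M|^{-1/p}\|\pi\|_{L^p(P\cap B_M)}\ge cM|\nabla\pi|,$$
because the set where $|\pi|$ is much smaller than $M|\nabla\pi|$ lies in a thin slab. Choose a deterministic $M\ge2R$ so large that, with probability greater than $1-\delta$, every affine $\pi$ satisfies
$$\operatorname{Osc}(\pi)\le\tfrac\delta2|B_M|^{-1/p}\|\pi\|_{L^p(P\cap B_M)}.$$
On this event there is a finite $N$ such that, for all smooth $v$,
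$$\operatorname{Osc}(v)\le\delta|B_M|^{-1/p}\|v\|_{L^p(P\cap B_M)}+N\|Dv\|_{L^p(P\cap B_N)}.\tag{2.4}$$

Otherwise take counterexamples $v_N$ with $\operatorname{Osc}(v_N)=1$. They are bounded in $L^p(P\cap B_M)$, and $Dv_N\to0$ in $L^p_{\rm loc}(P)$. By the Poincaré–Korn inequality on balls and connectedness of $P$, a subsequence converges in $L^p_{\rm loc}(P)$ to some $\pi\in\ker D$. Uniform integrability gives $\operatorname{Osc}(\pi)=1$. Fatou's lemma and the choice of $M$ give $\operatorname{Osc}(\pi)\le1/2$, a contradiction.

Now take $N$ deterministic and so large that (2.4) holds with probability at least $1-\delta$. Apply it to $v_x(y)=u_\varepsilon(x+\varepsilon y)$ in the environment $\tau_{x/\varepsilon}\omega$. Where it fails, use $\operatorname{Osc}(v)\le C_R\|v\|_{L^p(P\cap B_{2R})}$. Since $Dv_x$ carries a factor $\varepsilon$, Hölder's inequality and the ergodic theorem give
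$$\limsup_{\varepsilon\to0}\int_B\operatorname{Osc}(v_x)\,dx\le C\delta+C_R\delta^{1/p'}.$$
Letting $\delta\to0$ proves (2.3).

**Step 2: averages factorize.** Let $\rho_r$ be a standard mollifier at scale $r$. Write $\langle f\rangle=\rho_{\varepsilon R}*f$ and $\bar u_\varepsilon=\theta^{-1}\langle\chi_\varepsilon u_\varepsilon\rangle$. For $g=\chi g\in L^{p'}(\Omega)$ we claim that
$$\langle g_\varepsilon u_\varepsilon\rangle-\mathbb E[g]\,\bar u_\varepsilon\to0,\qquad \chi_\varepsilon(u_\varepsilon-\bar u_\varepsilon)\to0\qquad\text{in }L^1,\tag{2.5}$$
as first $\varepsilon\to0$ and then $R\to\infty$.

By truncation and Hölder's inequality we may assume that $g$ is bounded. By (2.3), both
$$\langle g_\varepsilon u_\varepsilon\rangle\langle\chi_\varepsilon\rangle-\langle g_\varepsilon\rangle\langle\chi_\varepsilon u_\varepsilon\rangle
\qquad\text{and}\qquad
\chi_\varepsilon\big(u_\varepsilon\langle\chi_\varepsilon\rangle-\langle\chi_\varepsilon u_\varepsilon\rangle\big)$$
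tend to zero in $L^1$ for fixed $R$. Also,
$$\lim_{\varepsilon\to0}\int_B|\langle g_\varepsilon\rangle-\mathbb Eg|^{p'}=|B|\,\mathbb E|\rho_R*g-\mathbb Eg|^{p'},$$
which tends to zero as $R\to\infty$ by the mean ergodic theorem. The same holds for $\chi$. Since $\chi_\varepsilon u_\varepsilon$ is bounded in $L^p$, (2.5) follows.

From now on let $R=R_\varepsilon\to\infty$ so slowly that $\varepsilon R_\varepsilon\to0$ and (2.5) holds for all components of all $\sigma\in\Sigma_0$.

**Step 3: compactness.** Suppose $W$ is elliptic. Choose finitely many $\sigma^j\in\Sigma_0$ whose means $\xi^j$ span $\{\mathbb E\sigma:\sigma\in\Sigma\}$. The operator $\mathcal Lu=(\xi^j\cdot Du)_j$ then has an injective symbol. By (2.1) and (2.5),
$$\xi^j\cdot D\bar u_\varepsilon=f^j_\varepsilon+\operatorname{div}h^j_\varepsilon,
\qquad f^j_\varepsilon=\langle\sigma^j_\varepsilon\cdot Du_\varepsilon\rangle,\quad h^j_\varepsilon=\xi^j\bar u_\varepsilon-\langle\sigma^j_\varepsilon u_\varepsilon\rangle.$$
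Here $f_\varepsilon$ is bounded in $L^1$ and $h_\varepsilon\to0$ in $L^1$. All these functions are smooth and supported in $B$.

Apply a smooth left inverse of the symbol, homogeneous of degree $-1$. This gives
$$\bar u_\varepsilon=\mathcal K*f_\varepsilon+\mathcal Th_\varepsilon,$$
where $\mathcal K$ is locally integrable and homogeneous of degree $1-d$, and $\mathcal T$ is a Mikhlin multiplier. The first term is precompact in $L^1(B)$ by the Fréchet–Kolmogorov theorem. The second tends to zero in measure, because $\mathcal T$ is of weak type $(1,1)$.

As $\bar u_\varepsilon$ is bounded in $L^p$, a subsequence converges in $L^1$ to some $u\in L^p$ that vanishes off $Q$. By (2.5) and interpolation, $u_\varepsilon\to u$.

**Step 4: regularity and the lower bound.** For $\sigma\in\Sigma_0$, (2.1) and (2.5) show that $\sigma_\varepsilon\cdot Du_\varepsilon\to\mathbb E\sigma\cdot Du$ in distributions. Since $|\sigma_\varepsilon|^{p'}\rightharpoonup\mathbb E|\sigma|^{p'}$, Hölder's inequality gives $\|\mathbb E\sigma\cdot Du\|_{L^p}\le\|\sigma\|_{L^{p'}(\Omega)}$. Thus $\mathcal Lu\in L^p$, and Mikhlin's theorem gives $\|u\|_{W^{1,p}(\mathbb R^d)}\le C$. Hence $u\in W_0^{1,p}(Q)$. This proves $1\Rightarrow2$.

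By Young's inequality,
$$\tfrac1p\chi_\varepsilon|Du_\varepsilon|^p\ge\sigma_\varepsilon\cdot Du_\varepsilon-\tfrac1{p'}|\sigma_\varepsilon|^{p'}.$$
Pass to weak limits of measures and take the supremum over $\Sigma_0$. By (2.2),
$$\liminf_{\varepsilon\to0}\int_{\varepsilon P}|Du_\varepsilon|^p\ge\int_QW(Du).\tag{2.6}$$

**Step 5: recovery sequences and necessity.** Ellipticity is not assumed in this step. Let $u\in C_c^\infty(Q)$ and $\delta>0$. Choose finitely many nonnegative $\eta_i\in C_c^\infty(Q)$ and rational $\xi_i$ such that $\sum\eta_i\le1$, with equality on $\operatorname{supp}u$, and $|Du-\xi_i|\le\delta$ on $\operatorname{supp}\eta_i$. Choose $\phi_i$, from a fixed countable subset of $\mathcal S$, that is $\delta$-optimal for $W(\xi_i)$. Then $u_\varepsilon=u+\varepsilon\sum\eta_i(\phi_i)_\varepsilon$ satisfies
$$Du_\varepsilon=\sum_i\eta_i\,(\xi_i+D\phi_i)_\varepsilon+O(\delta)+O_\delta(\varepsilon).$$
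Convexity, the ergodic theorem and a diagonal choice of $\delta$ give $u_\varepsilon\in C_c^\infty(Q)$ with
$$\|u_\varepsilon-u\|_\infty\to0,\qquad\limsup_{\varepsilon\to0}\int_{\varepsilon P}|Du_\varepsilon|^p\le\int_QW(Du).\tag{2.7}$$

Suppose $W(a\odot k)=0$ with $a,k\ne0$. For a nonzero $\eta\in C_c^\infty(Q)$, the functions $u^n=\eta(x)\sin(nk\cdot x)\,a$ have $W(Du^n)\le C$. By (2.7), we can choose $\varepsilon_n\to0$ and $u_{\varepsilon_n}$ with bounded norms such that
$$\chi_{\varepsilon_n}u_{\varepsilon_n}\rightharpoonup0,\qquad\|u_{\varepsilon_n}\|_{L^1(\varepsilon_nP)}\ge c>0.$$
The first property forces any limit to be zero, and the second excludes this. Thus $2\Rightarrow1$.

**Step 6: approximate extensions.** Assume 1 and put $E^\delta_\varepsilon u=\theta^{-1}\rho_\delta*(\chi_\varepsilon u)$. If $u_\varepsilon\to u$, then $E_\varepsilon^\delta u_\varepsilon\to\rho_\delta*u$ in $C^1$. Steps 3 and 4 therefore give, with $C$ independent of $\delta$,
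$$\limsup_{\varepsilon\to0}\|E^\delta_\varepsilon\|_{H_\varepsilon\to W^{1,p}}\le C,\qquad
\limsup_{\varepsilon\to0}\|E^\delta_\varepsilon-\mathrm{id}\|_{H_\varepsilon\to L^1(\varepsilon P)}\le C\delta.$$
Let $\delta=\delta(\varepsilon)\to0$ slowly and interpolate to obtain 3. Finally, $3\Rightarrow2$ by Rellich's theorem; the limit vanishes off $Q$ because $\chi_\varepsilon\rightharpoonup\theta>0$. ∎

**Proof of Corollary 2.** Let $u_\varepsilon\to u$ with bounded norms. With $v_x$ as in Step 1, the surface term equals
$$\frac1{|B_1|}\int_B\int_{\partial P(\tau_{x/\varepsilon}\omega)\cap B_1}F(v_x)\,d\mathcal H^{d-1}dx.$$
The local trace and Korn inequalities give an almost surely finite $N(\omega)$ such that
$$\|v\|_{L^1(\partial P\cap B_1)}\le N\big(\|v\|_{L^1(P\cap B_2)}+\|Dv\|_{L^p(P\cap B_2)}\big).$$
Apply this to $v_x-u(x)$. Where $N(\tau_{x/\varepsilon}\omega)\le n$, replacing $F(v_x)$ by $F(u(x))$ costs $o(1)$. Elsewhere it costs, in the limit, at most $C\,\mathbb E[\mathcal H^{d-1}(\partial P\cap B_1)1_{N>n}]$, which vanishes as $n\to\infty$. By the ergodic theorem, the surface term converges to $\gamma\int_QF(u)$.

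Each $\min(G,n)$ is bounded and uniformly continuous, so $\liminf\int_{Q\cap\varepsilon P}G(x,u_\varepsilon)\ge\theta\int_QG(x,u)$. Almost minimizers have bounded norms, so Theorem 1 and (2.6) give compactness and the lower bound. The matching upper bound follows from (2.7) and density of $C_c^\infty(Q)$. ∎

## 3. A connected vacant set close to every long path

In Sections 3–6, distances and diameters refer to the supremum norm. Points of a configuration carry their radii as marks. The notation $K\leftrightarrow T$ means that a path joins $K$ to $T$.

### Holes

Consider sites of $\mathbb Z^d$ that are good or bad, with a fixed finite range of dependence. Two sites are *$*$-adjacent* if they are at distance one. A site is *free* if it starts an infinite self-avoiding nearest-neighbour path of good sites. A *hole* $\mathsf H$ is a $*$-component of the non-free sites. Its boundary $\partial\mathsf H$ is the set of sites outside $\mathsf H$ that are $*$-adjacent to it.

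**Lemma 6.** If bad sites have sufficiently small probability, then for every $k\ge0$ a given site lies in a hole of diameter at least $k$ with probability at most $\frac12e^{-k}$. Almost surely, each $\partial\mathsf H$ is a nearest-neighbour connected set of free sites.

This is the standard Peierls argument. It uses two facts from [19]. The exterior boundary of a finite connected set is $*$-connected, and the exterior $*$-boundary of a finite $*$-connected set is connected. By the first, each hole is a bad $*$-cluster together with the sites it encloses, and counting $*$-connected sets gives the bound. The second gives the statement about $\partial\mathsf H$.

In particular, a lattice path between free sites can be rerouted through free sites, along the boundaries of the holes it meets.

### Sprinkling and seeds

Fix $\lambda<\lambda_1<\lambda_2<\lambda_3<\lambda_*$. *Cells* are the cubes $z+[-\frac12,\frac12)^d$ with $z\in\mathbb Z^d$. To *erase* a cell is to delete all balls centred in it. An *$\alpha$-layer* contains each cell independently with probability $\alpha$.

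We have
$$\inf_{k\ge1}\frac{\mathbb P(\mathrm{Poi}(\lambda_2)\ge k)}{\mathbb P(\mathrm{Poi}(\lambda_1)\ge k)}>1.$$
Coupling cell by cell therefore gives an $\alpha_0>0$ with the following property.

**(D)** If the cells of a Poisson process of intensity $\lambda_2$ are erased independently, each with probability at most $\alpha_0$, the result can be coupled to contain a Poisson process of intensity $\lambda_1$.

**Lemma 7.** For $\alpha,\beta\in(0,1)$ there is $\eta\in(0,\beta)$ with the following property. Let $K,T$ be bounded sets with $\operatorname{dist}(K,T)>3$, and let $B$ be a closed box with
$$\mathbb P_{\lambda_3}(K\leftrightarrow T\text{ in }V\cap B)\ge1-\eta.$$
Take a configuration that is prescribed arbitrarily in some cells within distance 1 of $K$, and is Poisson of intensity $\lambda_2$ elsewhere. Erase an independent $\alpha$-layer on the cells within distance 6 of $B$. Then $K\leftrightarrow T$ in $V\cap(B+\Lambda_4)$ with probability at least $1-\beta$.

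*Proof.* Let $U=\{\operatorname{dist}(\cdot,K)\le3\}$. The prescribed cells do not affect $V\setminus U$. Before erasing, call $y\in U$ a *contact* if a path from $T$ ends at $y$ and otherwise lies in $(V\cap B)\setminus U$. Let $N$ be the number of cells containing a contact. It has the same law as under $\mathbb P_{\lambda_2}$.

Add to a $\lambda_2$-process an independent process of intensity $\lambda_3-\lambda_2$. Each cell is covered by the new balls centred in it with some probability $a>0$, independently. Covering all contact cells separates $K$ from $T$ in $B$. Hence $\mathbb Ea^N\le\eta$, and $\mathbb P(N\le k)\le\eta a^{-k}$.

If the layer contains all cells within distance 5 of the cell of a contact $y$, then $y+\Lambda_4$ becomes vacant and completes the connection. When $N>k$, at least $ck$ of these events are independent. The failure probability is thus at most
$$\eta a^{-k}+(1-\alpha^{13^d})^{ck}.$$
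Choose $k$ and then $\eta$. ∎

Given an integer $m$, a site $y$ is a *seed* of a layer if the layer contains every cell centred in $y+\Lambda_{m+2}$. A *sector* is one of the $d2^d$ sets
$$Z=\{y\in\mathbb Z^d:\ n\le s_iy_i\le2n,\quad 0\le s_jy_j\le2n\text{ for }j\ne i\},\qquad s\in\{\pm1\}^d.$$
Let $T_Z$ be the union of the closed cells centred at the seeds in $Z$.

**Lemma 8.** Given $\alpha,\eta>0$, there are integers $m\ge4$ and $n\ge m+10$ such that, for every sector $Z$,
$$\mathbb P(\Lambda_m\leftrightarrow T_Z\text{ in }V\cap\Lambda_{2n})\ge1-\eta^2.$$
Here $V$ has intensity $\lambda_3$ and is independent of the $\alpha$-layer.

*Proof.* Choose $m$ so that $\Lambda_m$ meets an unbounded vacant component with probability close to one. A path from $\Lambda_m$ to $\partial\Lambda_{2n}$ meets a closed cell centred at each integer distance in $[n,2n]$ from the origin. At least $n/(2m+5)$ of these centres are seeds independently.

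For large $n$, the union of the events in the statement therefore has probability close to one. These events have equal probabilities, decrease with the Poisson process and increase with the layer. By Harris's inequality, each fails with probability at most $\mathbb P(\text{all fail})^{1/(d2^d)}$. ∎

**Proposition 9.** There is $L_0$ such that the following holds with $\mathbb P_{\lambda_1}$-probability tending to one as $R\to\infty$. Some path-connected set $\mathcal G\subset V\cap\Lambda_{4R}$ lies at distance less than $L_0$ from every path in $\Lambda_R$ of diameter at least $\log^2R$.

*Proof.* Let $\beta$ be small and put $\alpha=\alpha_0/(4d\,11^d+1)$. Take $\eta,m,n$ from Lemmas 7 and 8. We explore a Poisson process $X$ of intensity $\lambda_2$, revealing some cells and erasing some. A cell that is neither revealed nor erased is *unknown*.

Consider the points that are currently vacant and at distance greater than 1 from all unknown cells. They form an open set, which is determined by the current information and increases with time. Let $K$ be its component containing $0$. We only reveal cells within distance 1 of $K$. Initially we erase the cells centred in $\Lambda_{m+2}$, so that $K\supset\Lambda_m$.

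Say that $z\in\mathbb Z^d$ is *reached* if $K\supset x+\Lambda_m$ for some lattice point $x\in nz+\Lambda_{2n}$.

*Attempting an edge.* Suppose $z$ is reached through $x$ and a neighbour is not reached. By symmetry let the neighbour be $z+e_1$. Then $x_1<nz_1$. Choose the sector $Z$ with $i=1$, $s_1=1$ and $s_j(x_j-nz_j)\le0$ for $j\ne1$. Then
$$x+Z\subset n(z+e_1)+\Lambda_{2n}.$$
Put $B=x+\Lambda_{2n}$. Erase two fresh $\alpha$-layers on the cells centred in $nz+\Lambda_{5n}$. Let $T$ be the union of the closed cells centred at the seeds of the first layer in $x+Z$.

Next reveal, one at a time, unknown cells that are centred in $nz+\Lambda_{5n}$ and lie within distance 1 of the growing set $K$, until none remains. At that point every vacant point of $\overline K\cap(B+\Lambda_4)$ belongs to $K$. Hence every vacant path in $B+\Lambda_4$ that meets $K$ lies in $K$.

We claim that, given the past, $z+e_1$ is now reached with probability at least $1-2\beta$. By Lemma 8 and Markov's inequality, with probability at least $1-\eta$ the set $T$, regarded as fixed, satisfies
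$$\mathbb P_{\lambda_3}(x+\Lambda_m\leftrightarrow T\text{ in }V\cap B)\ge1-\eta.$$
If the old $K$ is within distance 3 of $T$, it meets $y+\Lambda_m$ for a seed $y\in x+Z$, and the attempt succeeds. Otherwise Lemma 7 applies to the old $K$ and the second layer. Indeed, $X$ is conditionally Poisson off the revealed cells, and the other erasures only help. This proves the claim.

*The exploration.* At stage $k=1,2,\dots$, attempt previously unattempted edges of $\mathbb Z^d\cap\Lambda_k$ from reached to unreached sites, until none remains. At the end of this stage, $K\subset\Lambda_{n(k+6)}$.

By the claim, we can couple the exploration with Bernoulli bond percolation of parameter $1-2\beta$ so that every attempted open edge succeeds. The open cluster of $0$ in $\Lambda_k$ is then reached by the end of stage $k$.

Call a site good if all its edges are open, and apply Lemma 6. With positive probability $0$ is free. Almost surely, the holes meeting $\Lambda_k$ have diameter $O(\log k)$. On these events, for all large $k$, every free site of $\Lambda_{k/2+1}$ is reached by stage $k$. Also, every path in $\Lambda_{nk/2}$ of diameter at least $\log^2k$ meets $nz+\Lambda_{n/2}$ for one such site $z$.

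*Conclusion.* Sample in advance the two layers for every directed edge, and one further layer that performs the initial erasure with positive probability. Each cell takes part in at most $4d\,11^d+1$ layers. By (D), the following decreasing event has positive $\mathbb P_{\lambda_1}$-probability:

> For all large $k$, some path-connected subset of $V\cap\Lambda_{n(k+6)}$ is at distance less than $3n$ from every path in $\Lambda_{nk/2}$ of diameter at least $\log^2k$.

By ergodicity, some translate of this event occurs almost surely. Take $L_0=3n$ and $k=\lceil3R/n\rceil$. ∎

## 4. Removing the sprinkling: proof of Theorem 3

We obtain the process of intensity $\lambda$ by thinning one of intensity $\lambda_1$. The thinning may create new long vacant paths. We must show that these also join $\mathcal G$.

**Lemma 10.** Fix $\mu\in(0,1)$ and $L_0$. For large $R$, put
$$\ell=2\log^2R,\qquad M=\frac{\log R}{\sqrt{\log\log R}}.$$
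Let $Y$ be a deterministic locally finite configuration with at most $M$ centres in each cube $z+\Lambda_{L_0+2}$, $z\in\Lambda_{2R}$. Suppose that a vacant set $\mathcal G$ for $Y$ is at distance less than $L_0$ from every path in $\Lambda_R$ of diameter at least $\ell$. Delete each ball independently with probability $\mu$. Then the resulting vacant set satisfies
$$\mathbb P\big(0\leftrightarrow\partial\Lambda_R\text{ in }V,\quad 0\not\leftrightarrow\mathcal G\text{ in }V\cap\Lambda_{2R}\big)\le e^{-\sqrt R/4}.$$

*Proof.* Only finitely many balls matter. Let $\mathcal A=\{0\leftrightarrow\mathcal G\text{ in }V\cap\Lambda_{2R}\}$. Let $K$ consist of $0$ and the points joined to it in $V\cap\Lambda_R$, and put $r=\sup_{y\in K}|y|$.

For $t\in[R/2,R]$, let $\mathbb P_t$ delete the ball centred at $y$ with probability
$$\mu_t(y)=\mu-\int_t^Rw_s(y)\,ds,\qquad w_t(y)=\frac\mu{4\ell}\exp\Big(-\frac{\big||y|-t\big|}\ell\Big).$$
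Then $\mu/2\le\mu_t\le\mu$ and $\mu_R=\mu$. For a function $\Phi$ of the configuration, let $\Phi^y$ be its value when $y$ is also deleted. Russo's formula reads
$$\frac d{dt}\mathbb E_t\Phi=\sum_{y\in Y}\frac{w_t(y)}{1-\mu_t(y)}\,\mathbb E_t[\Phi^y-\Phi].\tag{4.1}$$
In particular, $\frac d{dt}\mathbb P_t(\mathcal A)=\sum_yw_t(y)\pi_t(y)$, where $\pi_t(y)$ is the probability that $y$ is pivotal for $\mathcal A$.

We compare both the rate at which $K$ joins $\mathcal G$ and the rate at which it changes with
$$J_t=\sum_{v\in\mathbb Z^d:\ \operatorname{dist}(v,K)\le2}w_t(v).$$
Put $\Gamma=C\ell^dM(2/\mu)^M$, with $C$ a large constant. Note that $\Gamma=R^{o(1)}$.

*The rate of joining.* Suppose $r>2\ell$ and $\operatorname{dist}(v,K)\le2$. Then $K$ contains a path of diameter at least $\ell$ in $v+\Lambda_{\ell+3}$, and this path comes within distance $L_0$ of $\mathcal G$. So there is a lattice point $z$ with $|z-v|\le\ell+4$ such that deleting $I_z=Y\cap(z+\Lambda_{L_0+2})$ produces $\mathcal A$.

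Delete the points of $I_z$ in a fixed order, and consider the first deletion that produces $\mathcal A$. Requiring the preceding points to be deleted costs a factor of at least $(\mu/2)^M$. Hence
$$\mathbb P_t(\mathcal A^c,\text{ deleting }I_z\text{ produces }\mathcal A)\le(2/\mu)^M\sum_{y\in I_z}\pi_t(y).$$
All these $y$ satisfy $|y-v|\le2\ell$, so $w_t(v)\le e^2w_t(y)$. Summing over $z$ and $v$ gives
$$\frac d{dt}\mathbb P_t(\mathcal A)\ge\Gamma^{-1}\,\mathbb E_t\big[J_t\,1_{\mathcal A^c}1_{r>2\ell}\big].\tag{4.2}$$

*The rate of change.* Let $\kappa=R^{-1/2}$ and $\psi(s)=e^{-\kappa\max(s,0)}$. For $u\le R$ put $\Phi_u=1_{\mathcal A^c}\big(1-\psi(u-r)\big)$.

If $\Phi_u>0$, then $r<R$. So either $0$ is covered or $K$ is its entire vacant component. In either case, deleting a ball centred at distance greater than 1 from $K$ changes neither $K$ nor $\mathcal A$. Thus in every configuration
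$$\Phi_u^y-\Phi_u\ge-\Phi_u1_{\operatorname{dist}(y,K)\le1}.$$
Assign each such $y$ to its nearest lattice point. Then (4.1) gives, for fixed $u$,
$$\frac d{dt}\mathbb E_t\Phi_u\ge-\Gamma\,\mathbb E_t[J_t\Phi_u].\tag{4.3}$$

*The differential inequality.* Consider the Lipschitz function
$$f(t)=\mathbb E_t\big[1_{\mathcal A^c}\psi(t-r)\big]=1-\mathbb P_t(\mathcal A)-\mathbb E_t\Phi_t.$$
Write $s=t-r$. The variable $r$ takes finitely many values, so $s\neq0$ for almost every $t$. By (4.2) and (4.3),
$$f'(t)\le\mathbb E_t\Big[1_{\mathcal A^c}\Big(-\Gamma^{-1}J_t1_{r>2\ell}+\Gamma J_t\big(1-\psi(s)\big)+\psi'(s)\Big)\Big].$$
For large $R$, the inner bracket is at most $-\kappa\psi(s)/2$. There are three cases.

- If $s<0$, then $K$ contains a point of norm $t$, so $J_t\ge c/\ell$. Since $\psi=1$ and $\psi'=0$, the bracket is at most $-c/(\Gamma\ell)\le-\kappa$.
- If $0<s\le\sqrt R/\Gamma^2$, then $r>2\ell$ and $1-\psi(s)\le\Gamma^{-2}$. The first term absorbs the second, and $\psi'=-\kappa\psi$.
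- If $s>\sqrt R/\Gamma^2$, then $J_t\le CR^de^{-s/\ell}$. Since $s(\ell^{-1}-\kappa)\ge R^{1/2-o(1)}$, we have $\Gamma J_t\le\kappa\psi(s)/2$. Again $\psi'=-\kappa\psi$.

Thus $f'\le-\kappa f/2$, and $f(R)\le e^{-\kappa R/4}$. The event in the lemma is contained in $\mathcal A^c\cap\{r=R\}$, whose probability is at most $f(R)$. ∎

**Proof of Theorem 3.** We first show that
$$\mathbb P_\lambda(\mathcal U_R(V))\to1.\tag{4.4}$$
The box $\Lambda_{R/4}$ meets the unbounded component with probability tending to one, so only uniqueness needs proof.

Let $Y$ have intensity $\lambda_1$, and thin it with deletion probability $\mu=1-\lambda/\lambda_1$. With probability tending to one, Proposition 9 at scale $4R$ supplies a set $\mathcal G\subset\Lambda_{16R}$. The Poisson tail $(C/M)^M$ decays faster than any power of $R$. So, with probability tending to one, the hypotheses of Lemma 10 at scale $R/2$ hold around every point of $\Lambda_{3R}$.

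Condition on such a $Y$. Its spheres and the faces of the cells cut $\Lambda_{3R}$ into open connected pieces of diameter at most 1. By Warren's theorem [20], the complement of $k$ quadrics in $\mathbb R^d$ has at most $C_dk^d$ components. Hence there are at most $R^{d+1}$ pieces. Choose a point in each.

By Lemma 10, outside an event of probability $R^{d+1}e^{-c\sqrt R}$, every chosen point that is $(R/2)$-long after thinning is joined to $\mathcal G$ in $V\cap\Lambda_{4R}$. After thinning, each piece is either entirely vacant or entirely covered. Since $V$ is open, each $R$-long point of $\Lambda_{2R}$ is joined, within distance 2, to a chosen point, and that point is $(R/2)$-long. This proves (4.4).

Now fix a large $L$. Call $z$ good if the translate of $\mathcal U_L$ by $Lz$ occurs, and apply Lemma 6. Let $\square_z=Lz+\Lambda_{L/2}$, and let $A_z$ be the set of $L$-long points in $Lz+\Lambda_{2L}$. For good neighbours $z,z'$, the sets $A_z$ and $A_{z'}$ intersect. Paths of good sites therefore give vacant connections, and
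$$A_z=P\cap(Lz+\Lambda_{2L})\quad\text{for every free }z,\tag{4.5}$$
where $P$ is the unbounded component.

For large $R$, outside an event of probability $Ce^{-cR}$, all holes meeting $\Lambda_{4R/L}$ have diameter at most $R/(10L)$. Then $\Lambda_{R/4}$ contains a cube $\square_z$ with $z$ free. Every vacant path of diameter at least $R$ in $\Lambda_{3R}$ meets such a cube, at a point of $A_z\subset P$. Any two such paths are joined in $V\cap\Lambda_{4R}$ by rerouting around the holes. This proves both exponential bounds.

Lemma 6 in dimension two, applied to the sites of $\mathbb Z^2\times\{0\}$, gives slab percolation. ∎

## 5. Proof of Theorem 4(a)

Let $S$ be $V$ or $O$, as in the theorem. For $O$ we use the following result of Penrose and Pisztora [8]. If $\lambda>\lambda_c$, then with probability tending to one the intersection graph of the unit balls centred in $\Lambda_{4R}$ has exactly one component of spatial diameter at least $R/2$. This gives (4.4), and hence (4.5), for $O$ as well.

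Almost surely, the normals of the spheres through any point are linearly independent. Some direction therefore points out of all the corresponding balls, so $S$ is locally Lipschitz. Its surface intensity is at most that of the spheres, which is finite.

Fix a large $L$. On $\mathcal U_L$, let $A'$ be the component of $S\cap\operatorname{int}\Lambda_{21L}$ containing $A=A_0$. Let $b$ be the first ball, in a fixed enumeration of rational balls, that is contained in $A\cap\square_0$. Let $\pi u$ be the $L^2(b)$-projection of $u$ onto $\ker D$. There is an almost surely finite $N$ such that $b$ has radius at least $1/N$ and
$$\|u-\pi u\|_{L^p(A)}\le N\|Du\|_{L^p(A')}\quad\text{for smooth }u,\tag{5.1}$$
$$\|f\|_{L^{2d/(d-1)}(S)}\le N\|f\|_{H^1(S)}\quad\text{for smooth }f\text{ supported in }\Lambda_{2L}.\tag{5.2}$$
For (5.1), cover $A$ by finitely many bounded Lipschitz subdomains of $A'$, join them to $b$ by chains of balls in $A'$, and use the Poincaré–Korn inequality on each. Inequality (5.2) is the local Sobolev inequality.

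Strengthen the definition of a good site by requiring the translates of these three properties, with a large deterministic $N$. Goodness still has bounded range of dependence, so Lemma 6 and (4.5) apply.

For a free site $z$, let $\pi_zu$ be the corresponding projection. For $z$ in a hole $\mathsf H$, put $\pi_zu=\pi_yu$, where $y$ is the lexicographically first site of $\partial\mathsf H$. Let $h_z$ be 2 plus the largest diameter of a hole meeting $z+\Lambda_1$, with $h_z=2$ if there is none. Define
$$e_z(u)=\|Du\|_{L^p(P\cap(Lz+\Lambda_{21L}))},\qquad g_z(u)=h_z\sum_{|y-z|\le h_z}e_y(u).$$

For free neighbours $y,y'$, the ball chosen for $y'$ lies in $A_y\cap A_{y'}$. Comparing the two affine maps on that ball, (5.1) gives
$$|\pi_yu(x)-\pi_{y'}u(x)|\le C(1+|x-Ly|)(e_y+e_{y'}).$$
Summing along a simple path rerouted around the holes, we obtain
$$\sup_{\square_z}|\pi_zu-\pi_{z'}u|\le Cg_z(u)\qquad\text{whenever }|z-z'|\le1.\tag{5.3}$$
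The variable $h_0$ has exponential tails. So, if $\chi Du$ is stationary, Hölder's inequality gives
$$\|g_0(u)\|_{L^s(\Omega)}\le C_s\big(\mathbb E[\chi|Du|^p]\big)^{1/p},\qquad1\le s<p.\tag{5.4}$$

Take a smooth partition of unity $\eta_z=\eta(\cdot-Lz)$, with $\eta$ supported in $\Lambda_L$. For $u=\xi x+\phi$ with $\phi\in\mathcal S$, put $U=\sum_z\eta_z\,\pi_zu$. Since $D\pi_zu=0$, on $\square_0$ we have
$$|DU|=\Big|\sum_z(\pi_zu-\pi_0u)\odot\nabla\eta_z\Big|\le Cg_0(u).$$
The projections preserve constants, so $U-\xi x$ is $L\mathbb Z^d$-stationary. On $\square_0$ it is bounded by $C_{\xi,\phi}h_0$, which is integrable. The divergence theorem therefore gives $\xi=L^{-d}\,\mathbb E\int_{\square_0}DU$. By (5.4),
$$|\xi|\le C\big(\mathbb E[\chi|\xi+D\phi|^p]\big)^{1/p},$$
with $C$ independent of $\xi$ and $\phi$. Take the infimum over $\phi$. ∎

## 6. Proof of Theorem 4(b)

Take $p=2$ and $D=\nabla$, and fix a unit vector $\xi$. For a minimizing sequence $\phi_n$ for $W(\xi)$, the fields $\chi(\xi+\nabla\phi_n)$ converge in $L^2(\Omega)$ to a divergence-free field. Since $P$ is connected and locally Lipschitz, the limit equals $\chi\nabla u$ for some $u$ belonging to $H^1(P\cap\Lambda_R)$ for all $R$.

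Thus $u$ is harmonic in $P$ with Neumann boundary condition, and $\mathbb E[\chi|\nabla u|^2]=W(\xi)$. By De Giorgi–Nash–Moser theory, $u$ is continuous on $\overline P$. The estimates of Section 5 extend to such functions by density. We prove that almost surely
$$\sup_{x\in P\cap\Lambda_R}|u(x)-\xi\cdot x|=o(R).\tag{6.1}$$

**Step 1: a discrete majorant.** For free $z$, put $m_z=\sup_{P\cap\square_z}u$. For $z$ in a hole $\mathsf H$, put $m_z=\max_{y\in\partial\mathsf H}m_y$.

We have $u\le m_z$ on $P\cap\square_z$ for every $z$. Indeed, for $z\in\mathsf H$, the function equal to $(u-m_z)_+$ on the cubes of $\mathsf H$ and to zero elsewhere is an admissible test function. Its gradient therefore vanishes, and so does the function, because $P$ is connected and unbounded.

Let $\Phi$ be convex and nondecreasing. Put $w=\Phi(u)$, which is a subsolution, and $f_z=\Phi(m_z)$. For free $z$, apply Moser's local estimate, which follows from (5.2), to $(w-\pi_zw)_+$. Together with (5.1), it gives
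$$0\le f_z-\pi_zw\le C\|w-\pi_zw\|_{L^2(A_z)}\le Ce_z(w).$$
Chaining along the boundaries of holes as in (5.3), we obtain, for all neighbours $z,z'$,
$$|f_z-\pi_zw|+|f_z-f_{z'}|\le Cg_z(w).\tag{6.2}$$

**Step 2: sublinearity on average.** Fix $s$ with $2d/(d+2)<s<2$, and put $\zeta_z=m_z-L\xi\cdot z$. By (6.2) and (5.4), the increments of $\zeta$ are stationary and in $L^s(\Omega)$.

They have mean zero. For $u_n=\xi\cdot x+\phi_n$, the field $\pi_zu_n-L\xi\cdot z$ is stationary and integrable, so its increments have mean zero. By linearity, (5.3) and (5.4), the same holds for the increments of $\pi_zu-L\xi\cdot z$. Finally, $m_z-\pi_zu$ is stationary and integrable by (6.2).

By the ergodic theorem, the gradients of the multilinear interpolations of $n^{-1}\zeta(n\,\cdot)$ tend weakly to zero in $L^s_{\rm loc}$. By Rellich's theorem, these functions tend to zero in $L^2_{\rm loc}$ after subtracting constants. Comparing means on successive dyadic cubes shows that the constants also tend to zero. Thus
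$$\Big(n^{-d}\sum_{z\in\Lambda_n}\zeta_z^2\Big)^{1/2}=o(n).\tag{6.3}$$

**Step 3: uniform sublinearity.** Fix $\delta\in(0,1/4)$ and $x_0\in\Lambda_1$, and let $\varrho=\delta n$. Write $\|f\|_{q,a}$ for the normalized $\ell^q$ norm on the lattice points of $nx_0+\Lambda_a$. In this step, $C$ is deterministic and independent of $\delta$.

The stationary field
$$\Theta_y=\sum_{z:\,|z-y|\le h_z}h_z^{d+2}$$
has all moments. Almost surely, for all large $n$, we therefore have $\|\Theta\|_{2/(2-s),\,2\varrho}\le C$ and $h_z\le\log^2n$ on $\Lambda_{2n}$.

Let $\varrho\le a<b\le2\varrho$ with $b-a\ge\sqrt n$, and suppose $\Phi\ge0$. Since $g_z^s\le Ch_z^{d+2}\sum_{|y-z|\le h_z}e_y^s$, estimate (6.2) and Hölder's inequality give the first bound in
$$\|\nabla f\|_{s,a}\le C\|e(w)\|_{2,\,a+\log^2n}\le\frac C{b-a}\|f\|_{2,b}.$$
The second is Caccioppoli's inequality for $w$, combined with $0\le w\le f_z$ on $P\cap\square_z$.

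Let $\nu=ds/(2(d-s))>1$. The discrete Sobolev inequality gives
$$\|f\|_{2\nu,a}\le\frac{C\varrho}{b-a}\|f\|_{2,b}.$$
For $k\in\mathbb R$, apply this with $\Phi(t)=(t-k)_+^{\nu^j}$ and radii $a_j=\varrho(1+2^{-j})$:
$$\|(m-k)_+\|_{2\nu^{j+1},\,a_{j+1}}\le(C2^j)^{\nu^{-j}}\,\|(m-k)_+\|_{2\nu^j,\,a_j}.$$
Stop at the first $j$ with $\nu^j\ge\log n$. This takes $O(\log\log n)$ steps, so all the gaps $a_j-a_{j+1}$ exceed $\sqrt n$. On $O(n^d)$ sites, the maximum is bounded by a constant times the normalized $\ell^{2\log n}$ norm. Hence
$$\max_{nx_0+\Lambda_\varrho}(m-k)_+\le C\|(m-k)_+\|_{2,2\varrho}.$$

Take $k=Ln\,\xi\cdot x_0$. By (6.3), the right side is at most $C\delta n+o(n)$. Cover $\Lambda_1$ by finitely many cubes $x_0+\Lambda_\delta$, and let $\delta\to0$ along a sequence. This gives $\sup_{P\cap\Lambda_R}(u-\xi\cdot x)\le o(R)$. The same argument for $-u$ proves (6.1).

**Step 4: the martingale.** The process $\mathbf B$ is associated with the regular Dirichlet form $\frac12\int_P|\nabla f|^2$ on $H^1(P)$. It is conservative because volumes grow polynomially. Let $\mathbf u=(u^1,\dots,u^d)$ correspond to $\xi=e_1,\dots,e_d$. By the Fukushima decomposition, for almost every starting point, $M_t=\mathbf u(\mathbf B_t)$ is a continuous local martingale with
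$$\langle M^i,M^j\rangle_t=\int_0^t(\nabla u^i\cdot\nabla u^j)(\mathbf B_s)\,ds.$$
See [21, Ch. 5] for these facts.

As usual [22], the environment $\tau_{\mathbf B_t}\omega$ is stationary and reversible under $\mathbb P(\,\cdot\mid0\in P)$. It is also ergodic. An invariant function gives a function on $P$ invariant under the Neumann semigroup. This function is constant because $P$ is connected, and its value is a translation-invariant random variable.

The ergodic theorem and rotation invariance now give $t^{-1}\langle M^i,M^j\rangle_t\to\sigma^2\delta_{ij}$, where $\sigma^2=W(e_1)/\theta$ is positive by part (a). The martingale functional central limit theorem applies to $M$. By (6.1), for each $\delta>0$,
$$|\mathbf B_t-M_t|\le\delta|M_t|+C(\delta,\omega)\qquad\text{for all }t.$$
So $\mathbf B$ has the same scaling limit.

By stationarity, this proves the result for almost every starting point. For an arbitrary starting point in $P$, apply the strong Markov property on exiting a small ball. Its radius can be chosen so that almost every point of its boundary is among those already treated. ∎

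## 7. Proof of Proposition 5

Distances are now Euclidean. We build pockets behind narrow necks. The exponent $d-3/2$ below is the neck conductance exponent of Halperin, Feng and Sen [23].

Take $d$ centres $c_i$ near the vertices of a regular $(d-1)$-simplex with circumcentre $0$ and circumradius 1. Use adapted coordinates $(x',t)$ in which they lie in $\{t=0\}$ and $|c_i|^2=1+h$. For $h>0$, the $t$-axis avoids their balls.

A point $x$ outside these balls satisfies $2\max_ix'\cdot c_i<h+|x|^2$. Also, $\max_ix'\cdot c_i\ge c_0|x'|$ for a constant $c_0\in(0,1)$. Hence vacant points with $|x'|\le c_0$ satisfy
$$|x'|<(h+t^2)/c_0.\tag{7.1}$$

Fix a small $a>0$ and assume $h<a^2/4$. Add a ball centred within $a^2$ of $(0,1+3a)$. It misses $\{t\le2a\}$ and covers the part of the region (7.1) with $4a\le t\le5a$.

Let $\zeta$ be smooth, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. Multiply $\zeta(t/\sqrt h)$ by a cutoff that equals 1 on $\{|x'|\le c_0/2,\ 0\le t\le4a\}$ and vanishes for $|x'|\ge c_0$ or $t\ge5a$. This gives a function $v\in C_c^\infty$. On the vacant set, its gradient is supported in $\{0\le t\le\sqrt h,\ |x'|\le2h/c_0\}$. Therefore
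$$\int_V|\nabla v|^2\le Ch^{d-3/2}.$$
On the vacant balls of radius $a^2/4$ about $(0,a)$ and $(0,-a)$, the function $v$ equals 1 and 0 respectively. By Poincaré's inequality, any extension $U$ satisfies $\int_{B_1}|\nabla U|\ge c$, uniformly in $h$.

Fix a small $h_0>0$. Call the origin a *trap* if both of the following hold:

- $B_{10}$ contains exactly $d+1$ centres, placed as above with $h\in(h_0,2h_0)$;
- after these balls are removed, the origin lies in an unbounded vacant component.

The two conditions are independent. The second has probability at least $\theta$. The first has probability at least $ch_0$, because the circumradius is a smooth function of the centres with nonzero derivative. So a trap has probability $\nu\ge ch_0$. In a trap, the negative $t$-axis joins both small balls to the vacant shell $B_9\setminus\overline{B_3}$, and hence to $P$.

Sum the functions $v$ over the traps at those points of $30\mathbb Z^d$ whose 10-neighbourhoods lie in $\varepsilon^{-1}Q$. Rescale to $u_\varepsilon(x)=\varepsilon\sum v(x/\varepsilon)$. By the ergodic theorem, any extensions $U_\varepsilon$ satisfy
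$$\liminf_{\varepsilon\to0}\|\nabla U_\varepsilon\|_{L^1(Q)}\ge c\nu,\qquad
\limsup_{\varepsilon\to0}\|u_\varepsilon\|_\varepsilon\le C\big(\nu h_0^{d-3/2}\big)^{1/2}.$$
The ratio is at least $c\,h_0^{(5-2d)/4}$. For $d\ge3$ this tends to infinity as $h_0\to0$. ∎
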